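\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newcommand{\bbP}{\mathbb{P}}\newcommand{\bbZ}{\mathbb{Z}}\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}\newcommand{\bbA}{\mathbb{A}}\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cO}{\mathcal{O}}\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}\newcommand{\cS}{\mathcal{S}}\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}\newcommand{\cZ}{\mathcal{Z}}\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fM}{\mathfrak{M}}\newcommand{\fT}{\mathfrak{T}}\newcommand{\fV}{\mathfrak{V}}
\newcommand{\fP}{\mathfrak{P}}\newcommand{\fW}{\mathfrak{W}}\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fB}{\mathfrak{B}}\newcommand{\fD}{\mathfrak{D}}\newcommand{\fX}{\mathfrak{X}}
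\newcommand{\tV}{\widetilde{\mathfrak{V}}}
\newcommand{\PP}{\mathrm{PP}}\newcommand{\ev}{\mathrm{ev}}\newcommand{\res}{\mathrm{res}}
\newcommand{\Tot}{\mathrm{Tot}}\newcommand{\amb}{\mathrm{amb}}\newcommand{\GW}{\mathrm{GW}}
\newcommand{\bt}{\mathbf{t}}\newcommand{\sfs}{\mathsf{s}}
\newcommand{\GIT}{/\!\!/}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{construction}[subsubsection]{Construction}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{example}[subsubsection]{Example}

\title{Wall-crossing between logarithmic maps and quasimaps}
\author{Claude}
\date{Autonomous unpublished manuscript}

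\begin{document}

\begin{abstract}
Let $D$ be a simple normal crossings divisor in a smooth projective GIT quotient $X$. We prove a wall-crossing formula, in every genus, between the virtual classes of stable logarithmic maps and of logarithmic quasimaps to $(X,D)$. The corrections are punctured Gromov--Witten classes, governed by a logarithmic $I$-function with piecewise polynomial coefficients. The same method gives a mirror theorem for any smooth projective $X$ when the components of $D$ are nef: an explicit modification of the $J$-function of $X$ determines all genus zero logarithmic invariants with ambient insertions. The proofs rest on the contraction morphism of projective space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Results}

Let $X$ be a smooth projective variety and let $D=D_1+\dots+D_r$ be a simple normal crossings divisor. When $X$ is a GIT quotient, maps from smooth curves with prescribed tangency along $D$ can be compactified by stable logarithmic maps or by logarithmic quasimaps. We compare the two virtual classes.

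We write $\vartheta^v$ for a marking of contact order $v\in\bbZ^r$. A marking has a tropical position $p\in\bbR^r_{\geq0}$. We may insert a piecewise polynomial function of $p$, provided that it vanishes on $\{p_i=0\}$ whenever $v_i<0$. For a curve class $\beta$, let $d_i=D_i\cdot\beta$ and
\[
\Gamma_\beta(z)=\prod_{i=1}^r\prod_{l=1}^{d_i}(D_i+lz),\qquad \lambda=\min_{d_i>0}\frac{p_i}{d_i}.
\]
Let $I_\beta$ be the coefficient of $q^\beta$ in the usual $I$-function of the stratum $\bigcap_{d_i<0}D_i$. We set
\begin{equation}\label{eq:introI}
I^{\log}_\beta(z)=I_\beta(z)\,\Gamma_\beta(z)\,\frac{\lambda}{z+\psi+\lambda}\,\vartheta^{-d},\qquad \mu_\beta=\big[zI_\beta^{\log}(z)\big]_+\Big|_{z=-\psi}.
\end{equation}
The fraction is expanded in $z^{-1}$, and it is $1$ if no $d_i$ is positive.

Let $\langle\phi_1,\dots,\phi_n\rangle^e_{g,\beta}$ denote the virtual class of $(1/e)$-stable logarithmic quasimaps with insertions $\phi_a$, pushed forward to the space of quasimaps to $\bbP^N\supseteq X$. For $e=0$ this is logarithmic Gromov--Witten theory, and for $e\gg0$ it is the theory of \cite{Sha24}. The main result is the following.

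\begin{maintheorem}[Theorem \ref{thm:wallcrossing}]\label{main:wc}
Let $X$ be a GIT quotient as in Section \ref{subsec:settings}, and let $e\geq1$ with $e(2g-2+n)+\deg\beta>0$. Then
\[
\langle\phi_1,\dots,\phi_n\rangle^e_{g,\beta}=\sum_{k\geq0}\frac1{k!}\sum_{\substack{\beta=\beta_0+\dots+\beta_k\\ 0<\deg\beta_a\leq e\ (a\geq1)}}c_*\langle\phi_1,\dots,\phi_n,\mu_{\beta_1},\dots,\mu_{\beta_k}\rangle^0_{g,\beta_0},
\]
where $c$ turns the last $k$ markings into basepoints and contracts the unstable rational tails.
\end{maintheorem}

No positivity is required of $X$ or $D$. Under positivity assumptions the corrections disappear.

\begin{maincorollary}[Corollary \ref{cor:Fano}]
If $X$ is toric, each $D_i$ is nef or torus invariant, and $-(K_X+D)$ is ample, then the logarithmic Gromov--Witten and quasimap invariants of $(X,D)$ agree in every genus.
\end{maincorollary}

If the $D_i$ are nef, the method does not need a GIT presentation. It then gives a mirror theorem. Let $\sum_\beta q^\beta J_\beta(\bt,z)$ be the big descendant $J$-function of $X$. We allow the coefficients of $\bt$ to involve contact orders and piecewise polynomials, and we put
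\[
\hat I(\bt,z)=\sum_\beta q^\beta\,\Gamma_\beta(z)\,J_\beta(\bt,z)\,\vartheta^{-D\cdot\beta}.
\]
Construction \ref{constr:E} defines an elementary operator $E$, which generalises the fraction in \eqref{eq:introI}. Equation \eqref{eq:pairing} defines a pairing $(\ ,\ )$ by an integral over a stratum of $D$.

\begin{maintheorem}[Theorem \ref{thm:mirror}]\label{main:mirror}
Let $X$ be any smooth projective variety and let each $D_i$ be nef. Put $\mu=[zE\hat I(\bt,z)-z]_+|_{z=-\psi}$. For every insertion $\phi$ without descendants,
\[
\sum_{\beta,k}\frac{q^\beta}{k!}\Big\langle\frac{\phi}{z(z-\psi)},\mu,\dots,\mu\Big\rangle^{\GW}_{0,1+k,\beta}=\big[(\phi,\hat I(\bt,z))\big]_{\leq-2}.
\]
The mirror map $\bt\mapsto\mu$ is bijective. Hence this identity determines all pointed genus zero logarithmic and punctured invariants of $(X,D)$ whose insertions are built from $A^*(X)$, descendants and piecewise polynomials.
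\end{maintheorem}

As an application, Example \ref{ex:PN} gives a closed formula for the one-pointed invariants of $\bbP^N$ relative to an anticanonical divisor with at most $N$ components.

The proofs have two parts. The first, Theorem \ref{thm:universal}, has no logarithmic content. It is a wall-crossing identity for an \emph{arbitrary} Chow class on the Artin stack of semistable quasimaps to $\bbP^N$, and it reduces wall-crossing to a splitting formula along a single rational tail. The second, Theorem \ref{thm:splitting}, proves that splitting formula for logarithmic virtual classes.

\subsection{Context}

For $D=0$, the wall-crossing formula was conjectured by Ciocan-Fontanine and Kim, who proved it for semipositive toric varieties and for complete intersections in projective space \cite{CK17,CK20}. Zhou proved it in general, by localisation on a master space \cite{Zho22}. The contraction morphism for $\bbP^N$ appears in \cite{PR03,MOP11}. Cobos Rabano \cite{Cob24} extends it to a closed substack of the space of maps to a toric variety, with the aim of comparing the two theories through contractions. For $D=0$ our argument gives such a proof of Zhou's theorem for non-orbifold targets. We push cycles forward to $\bbP^N$ before contracting, so a contraction for $X$ itself is not needed.

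Battistella and Nabijou \cite{BN21} constructed relative quasimaps in genus zero for smooth very ample divisors in toric varieties, and related them to the relative $I$-function. They proposed to compute logarithmic invariants by wall-crossing. Shafi \cite{Sha24} constructed logarithmic quasimaps in all genera, and \cite{CMS24} proves a degeneration formula and a local/logarithmic correspondence for them. In both papers the wall-crossing is left conjectural. Theorem \ref{main:wc} supplies its statement and its proof.

Mirror theorems are known for smooth nef divisors \cite{FTY19} and for multi-root stacks \cite{TY23}. For $r=1$, the $I$-function \eqref{eq:introI} is that of \cite{FTY19}. For $r\geq2$, the multi-root theory differs from the logarithmic one \cite{NR22,BNR24a}. The $I$-function of \cite{TY23} has one linear denominator for each $d_i>0$, whereas \eqref{eq:introI} has only one in total. The logarithmic mirror map can therefore be non-trivial when the orbifold one is trivial. In \cite{BNR24a}, genus zero logarithmic invariants are reconstructed from root stacks of a blow-up which depends on the numerical data. Theorem \ref{main:mirror} gives a single formula for all of them, in terms of $X$ alone.

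We borrow several ideas. Pushing forward to quasimaps to $\bbP^N$ goes back to \cite{Giv98,Ber00} and is central in \cite{CK20}. Light markings are used as in \cite{CK16}. The stack of semistable quasimaps occurs in \cite{Zho22}, and its contraction is studied in \cite{Ste26}. Punctures are from \cite{ACGS}, and we treat them through the puncturing locus of \cite{BNR24b}. General logarithmic splitting theorems can be found in \cite{ACGS,HHS26}; the one we need is proved directly.

\subsection{Outline of the paper}

Section \ref{sec:background} introduces the stacks of quasimaps and their $I$-functions. Section \ref{sec:universal} proves the wall-crossing identity for arbitrary cycles. In Section \ref{sec:log} we define the logarithmic classes and the operator $E$. In Section \ref{sec:splitting} we split off a rational tail and deduce Theorem \ref{main:wc}. Section \ref{sec:mirror} contains the mirror theorem and examples.

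\section{Background}\label{sec:background}

\subsection{Conventions}

We work over $\mathbb C$, with rational coefficients. We use the Chow homology $A_*$ of derived Artin stacks from \cite{Kha}. It depends only on the classical truncation, and it agrees with that of \cite{Kre99} for stacks of finite type with affine stabilisers. It is homotopy invariant and has pushforwards along proper morphisms of Deligne--Mumford type. A quasi-smooth morphism $f$ has a bivariant class $f^!$, which is compatible with composition, derived base change and proper pushforward. This class recovers the usual virtual pullback.

Mapping stacks are derived unless we say otherwise. We tacitly replace stacks of curves by large open substacks of finite type. For a Laurent series in $z^{-1}$, the symbols $[\ ]_+$ and $[\ ]_{\leq-2}$ keep the powers $z^k$ with $k\geq0$ and with $k\leq-2$.

Let $\cA=[\bbA^1/\Gm]$, and let $\xi_1,\dots,\xi_r$ be the coordinates of $\cA^r$. The divisor $D$ defines a smooth morphism $X\to\cA^r$. For $v\in\bbZ^r$ we put
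\[
D_v=\bigcap_{v_i\neq0}D_i,\qquad D^-_v=\bigcap_{v_i<0}D_i,\qquad \cA^-_v=\{\xi_i=0\text{ for }v_i<0\}\subseteq\cA^r.
\]

\subsection{Curves and tails}

Let $M$ be a finite set. We denote by $\fM_{g,n|M}$ the stack of $n$-marked prestable curves with \emph{light} markings indexed by $M$. Light markings are non-special points, and they may coincide. The first $n$ markings are called \emph{heavy}. A point of the mapping stack $\fM_{g,n|M}(\cA^r)$ is such a curve with $r$ line bundle-section pairs $(L_i,s_i)$.

Let $\fT_M\subset\fM_{0,1|M}$ be the locus of smooth curves, which we call \emph{tails}. The heavy marking of a tail is $\infty$, and $z$ is its cotangent class. Forgetting a light marking is an affine bundle, and $\fT_{\{y\}}=B\Gm$. Hence $A_*(Y\times\fT_M)=A_*(Y)[z]$. The gluing morphism
\[
j\colon\fM_{g,n+1|M'}\times\fT_{M''}\to\fM_{g,n|M'\sqcup M''}
\]
is unramified of codimension one. Its normal bundle $\Theta$ has first Chern class
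\[
\theta=-z-\psi,
\]
where $\psi$ is the cotangent class of the marking $\star=n+1$.

A line bundle $L$ of degree $k$ on a tail is determined by its fibre at $\infty$. By Taylor expansion at $\infty$, the bundle $H^0(L(-\infty))$ has Euler class $\prod_{l=1}^k(c_1(L|_\infty)+lz)$. Let $\fT_{M,d}$ be the \emph{classical} stack of maps of multidegree $d$ from tails to $\cA^r$. It follows that evaluation at $\infty$ defines an affine bundle
\begin{equation}\label{eq:affine}
\fT_{M,d}\to\cA_d^-\times\fT_M,\qquad\text{with Euler class }\ \Gamma_d(z)=\prod_i\prod_{l=1}^{d_i}(D_i+lz).
\end{equation}
Here $D_i$ stands for $c_1(L_i|_\infty)$.

\subsection{Contraction}

The following is the construction of \cite{PR03}; see \cite{KMMP} for a derived version.

\begin{construction}\label{constr:contraction}
Let $\fM'$ be the stack of morphisms $\rho\colon C'\to C$ of $n$-marked prestable curves which contract finitely many rational trees to non-special points and are isomorphisms elsewhere. We give $C'$ further distinct markings $y_a$, for $a\in M$, such that each $\rho(y_a)$ is non-special. The stack $\fM'$ is \'etale over $\fM_{g,n+|M|}$ and smooth over $\fM_{g,n}$.

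Consider the smooth stack of pairs $(\rho,L)$, where $L$ is a line bundle on $C'$ of non-negative degree on every contracted component. Both universal curves are smooth stacks, and $\rho$ is an isomorphism away from a codimension two locus in $C$. So $L$ extends uniquely to a line bundle $\bar L$ on $C$. We have $\rho^*\bar L=L(F)$, where the multiplicity of an exceptional divisor in $F$ is the degree of $L$ on its general fibre. Thus $F$ is effective.

Since $R\rho_*\cO=\cO$, we obtain a morphism of perfect complexes $R\Gamma(C',L)\to R\Gamma(C,\bar L)$. This defines a morphism $(\rho,L,s)\mapsto(C,\bar L,\bar s)$ of derived stacks. It is quasi-smooth, because the stacks of line bundles are smooth and $H^1(C',L)\to H^1(C,\bar L)$ is surjective. It changes nothing near the special points of $C$, so it commutes with gluing.
\end{construction}

\subsection{Quasimaps to projective space}

Let $N\geq1$ and let $\cP_{g,n,h}$ be the stack of prestable quasimaps $(C,L,u)$ of degree $h$ to $\bbP^N$. For $e\geq1$, a quasimap is \emph{$e$-stable} if its basepoints have length at most $e$ and $\omega_{\log}^{e}\otimes L$ is ample. This is $\epsilon$-stability for $\epsilon=1/e$. By a $0$-stable quasimap we mean a stable map. The $e$-stable locus $P^e_{g,n,h}$ is a proper Deligne--Mumford stack \cite{CKM14}.

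Let $\cT_e\subset\cP_{0,1,e}$ be the locus with smooth source, and let $H$ be the hyperplane class. Evaluation at $\infty$ makes $\cT_e$ an affine bundle over $\bbP^N\times\fT_\emptyset$, with Euler class
\[
\Pi_e(z)=\prod_{l=1}^e(H+lz)^{N+1}.
\]
For every $Y\to\bbP^N$ we identify $A_*(Y\times_{\bbP^N}\cT_e)$ with $A_*(Y)[z]$ by smooth pullback.

\subsection{Quasimaps to $X$}\label{subsec:settings}

We treat two settings at once.

\smallskip
\noindent\textbf{Setting (G).} Here $X=W\GIT_\chi G$ as in \cite{CKM14}. So $W$ is an affine local complete intersection variety and $G$ is reductive. The semistable locus is smooth and equals the stable locus, and $G$ acts freely on it. Each $D_i$ is cut out by a section of an equivariant line bundle on $W$, so $X\to\cA^r$ extends to $\fX=[W/G]$. After replacing $\chi$ by a multiple, its sections define a morphism $\fX\to[\bbA^{N+1}/\Gm]$ which preserves basepoints and their lengths. We always take $M=\emptyset$, and $\cQ_{g,n|M,\beta}$ is the derived stack of prestable quasimaps of class $\beta$.

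\smallskip
\noindent\textbf{Setting (N).} Here $X\subseteq\bbP^N$ is any smooth projective variety and every $D_i$ is nef. The stack $\cQ_{g,n|M,\beta}$ parametrises a point $\rho\colon C'\to C$ of $\fM'$ and a map $f\colon C'\to X$ of class $\beta$, such that $(\rho,f)$ is a stable map to $C\times X$. It is open in the derived mapping stack over $\fM'$.

\smallskip
Put $\deg(\beta,M)=H\cdot\beta+|M|$. In both settings we have morphisms
\[
\sfs\colon\cQ_{g,n|M,\beta}\to\fM_{g,n|M}(\cA^r),\qquad\iota\colon\cQ_{g,n|M,\beta}\to\cP_{g,n,\deg(\beta,M)}.
\]
In setting (G) they are given by composition. In setting (N) they are given by Construction \ref{constr:contraction}, and for $\iota$ we also twist by the divisor $\sum_{a\in M}\rho(y_a)$. So light markings count as basepoints, and every contracted tree lies over a basepoint.

\begin{lemma}\label{lem:Q}
In both settings the following hold.
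\begin{enumerate}[(i)]
\item The morphism $\sfs$ is quasi-smooth.
\item The morphism $\iota$ is proper and of Deligne--Mumford type.
\item The derived base change of $\cQ_{g,n|M,\beta}$ along $j$ is
\[
\coprod_{\beta'+\beta''=\beta}\cQ_{g,n+1|M',\beta'}\times_X\cQ^{\mathrm{sm}}_{0,1|M'',\beta''},
\]
compatibly with $\sfs$ and $\iota$. Here $\mathrm{sm}$ means that $C$ is smooth.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) In setting (G), the complex $u^*\mathbb T_{\fX/\cA^r}$ has amplitude $[-1,1]$ and is a vector bundle away from the basepoints. So its hypercohomology vanishes in degrees above one. In setting (N), combine the smoothness of $X\to\cA^r$ with Construction \ref{constr:contraction}.

(ii) In setting (G), the claim is smooth local on the target, so we may add markings until the quasimap is $0^+$-stable. Then $\iota$ is a morphism between proper Deligne--Mumford stacks \cite{CKM14}.

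In setting (N), the stack $\cQ$ is separated and of Deligne--Mumford type over $\fM_{g,n}$. Take a quasimap $(C,L,u)$ over a discrete valuation ring, with base locus $B$, and a lift of its generic fibre. After a base change, the lift extends to a stable map $C'\to C\times X$. Over $C\setminus B$, the graph of $u$ is also a stable model. By uniqueness of stable limits, $C'\to C$ is an isomorphism there. The closures of the points $\rho(y_a)$ lie in $B$. So the limit is a point of $\cQ$. Its image under $\iota$ agrees with $(L,u)$ outside finitely many regular closed points of the total space, hence everywhere.

(iii) A nodal curve is the pushout of its two parts along the node, and there are no basepoints at the node.
\end{proof}

Only finitely many classes $\beta$ of each degree occur; in setting (G) see \cite[\S3.2]{CKM14}.

\subsection{$I$-functions}\label{subsec:I}

Let $e=\deg(\beta,M)>0$ and $d=D\cdot\beta$. Define
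\[
\cT_{\beta,M}=\cQ^{\mathrm{sm}}_{0,1|M,\beta}\times_{\fT_M(\cA^r)}\fT_{M,d}.
\]
This stack is quasi-smooth. In setting (N) it equals $\cQ^{\mathrm{sm}}_{0,1|M,\beta}$. In setting (G) it parametrises quasimaps from tails to the derived zero locus in $\fX$ of the $s_i$ with $d_i<0$. It has a proper morphism to the smooth stack $D_d^-\times_{\bbP^N}\cT_e$.

Let $\omega=\prod_{a\in M}\ev_a^*(\gamma_a)\psi_a^{k_a}$, where $\gamma_a\in A^*(X)$ and the cotangent lines are those of $C'$. We define $I_\beta(\omega)\in A^*(D_d^-)[z^{\pm1}]$ by
\begin{equation}\label{eq:defI}
(\ev_\infty,\iota)_*\big(\omega\cap[\cT_{\beta,M}]^{\mathrm{vir}}\big)=\Pi_e(z)\,I_\beta(\omega).
\end{equation}
This is the usual $I$-function. Indeed, after pulling back along $B\Gm\to\fT_\emptyset$, we have an equivariant proper map from an open part of the graph space to a vector bundle over $D_d^-$. The fixed locus of this bundle is the zero section, and its Euler class is $\Pi_e$. By virtual localisation \cite{GP99}, $I_\beta(\omega)$ is the contribution of the fixed locus on which all the degree and all the light markings lie over $0\in\bbP^1$.

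So in setting (G), $I_\beta=I_\beta(1)$ is the coefficient of $q^\beta$ in the small $I$-function of $D_d^-$, as in \cite{CK14}. In setting (N) we get the terms of the $J$-function:
\begin{equation}\label{eq:J}
I_\beta(\omega)=\ev_{0*}\frac{\omega\cap[\overline{\mathcal M}_{0,1+|M|}(X,\beta)]^{\mathrm{vir}}}{z(z-\psi_0)},\qquad\text{except that}\quad I_0(\ev_1^*(\gamma)\psi_1^k)=\frac{\gamma\,(-z)^k}{z}.
\end{equation}

\section{Wall-crossing for arbitrary cycles}\label{sec:universal}

Throughout this section $e\geq1$ is fixed, together with $g,n,h$ such that $e(2g-2+n)+h>0$. We write $\cT=\cT_e$ and $\Pi=\Pi_e$.

\subsection{Semistable quasimaps}

\begin{definition}
A quasimap to $\bbP^N$ is \emph{semistable} if its basepoints have length at most $e$, the bundle $\omega_{\log}^e\otimes L$ is nef, and $\omega_{\log}^e\otimes L^2$ is ample. For a finite set $K$ of extra heavy markings, $\cS_K\subseteq\cP_{g,n+|K|,h-e|K|}$ denotes the semistable locus.
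\end{definition}

The stack $\cS_K$ is of finite type and has affine stabilisers. The total degree of $\omega^e_{\log}\otimes L$ is positive and independent of $K$. So the components on which this bundle has degree zero are unmarked rational components of degree $e$ with a single node. We call them \emph{$e$-tails}. They are pairwise disjoint.

Let $P_K^-\subseteq\cS_K$ be the locus with no $e$-tail, and let $P_K^+\subseteq\cS_K$ be the locus with no basepoint of length $e$. These are the $e$-stable and the $(e-1)$-stable loci. There are morphisms
\[
c\colon\cS_K\to P_K^-,\qquad b_a\colon P^-_{K\sqcup a}\to P^-_K,\qquad j_a\colon\cS_{K\sqcup a}\times_{\bbP^N}\cT\to\cS_K.
\]
The first contracts the $e$-tails to basepoints of length $e$. The second replaces the marking $a$ by a basepoint of length $e$. The third glues an $e$-tail at $a$. They satisfy
\begin{equation}\label{eq:cj}
c\circ j_a=b_a\circ c\circ\mathrm{pr}_1.
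\end{equation}
The morphism $j_a$ is an open and closed part of the base change of $j$, so it has a Gysin map. It is finite, since an $e$-tail can only specialise to an $e$-tail.

Let $\cZ\cong\bbP^N\times B\Gm$ be the closed substack of $\cT$ where there is a basepoint of length $e$. Its complement is $\cT^+=P^{e-1}_{0,1,e}$.

\begin{lemma}\label{lem:tail}
We have $z\,[\cZ]=\Pi(z)$. For $Y\to\bbP^N$ and $f\in A_*(Y)[z]$, the pushforward of $f$ along $Y\times_{\bbP^N}\cT^+\to Y$ is
\[
\res f:=\text{the coefficient of }z^{-1}\text{ in }zf(z)/\Pi(z).
\]
\end{lemma}

\begin{proof}
Add a light marking $y$ to the tail. The locus where $y$ is a basepoint of length $e$ is a section of an affine bundle, so its class is $\Pi$. Inside the preimage of $\cZ$, it is a divisor of class $z$. This gives the first claim.

Both the pushforward and $\res$ therefore vanish on multiples of the polynomial $\Pi/z$, which has degree $e(N+1)-1$. It remains to compare them on $z^k$ for $k\leq e(N+1)-2$. The fibres of $\cT^+\to\bbP^N$ are weighted projective stacks of dimension $e(N+1)-2$. The weight $1$ occurs $N$ times, and each of $2,\dots,e$ occurs $N+1$ times. So both maps vanish on $z^k$ below the top degree. In the top degree both give $(e!)^{-N-1}$.
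\end{proof}

\subsection{Creating and removing markings}

Define
\[
\partial_a=j_a^!\colon A_*(\cS_K)\to A_*(\cS_{K\sqcup a})[z],\qquad T_a=j_{a*}\colon A_*(\cS_{K\sqcup a})[z]\to A_*(\cS_K).
\]
Our main operator is
\[
R_a\colon A_*(\cS_K)\to A_*(\cS_{K\sqcup a}),\qquad R_a\gamma=\Big[\frac{z\,\partial_a\gamma}{\Pi(z)}\Big]_+\Big|_{z=-\psi_a}.
\]
It preserves dimension, because $\cT\to\bbP^N$ has relative dimension $e(N+1)-2$.

Let $\cB_K$ parametrise a point of $\cS_K$ together with a point $y$ of the curve such that $u$ vanishes on the divisor $ey$. It is closed in the universal curve and quasi-finite over $\cS_K$, so it is finite over $\cS_K$. Twist down by $ey$ and regard $y$ as a marking $a$. The result is semistable, except that $a$ may lie on a rational component of degree zero whose only other special point is a node. Such a component is an expansion of length one at $a$. Contracting it identifies $\cB_K$ with $\cS_{K\sqcup a}\times\cA$, and the expanded locus is the origin of $\cA$. Pulling back to $\cB_K$ and pushing forward defines
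\[
B_a\colon A_*(\cS_{K\sqcup a})\to A_*(\cS_K),\qquad (B_a\gamma)|_{P^-}=b_{a*}(\gamma|_{P^-}),\qquad(B_a\gamma)|_{P^+}=0.
\]

\begin{lemma}\label{lem:commute}
For distinct labels $a$ and $a'$ we have
\[
R_{a'}T_af=T_aR_{a'}f-\res f,\qquad R_{a'}B_a\gamma=B_aR_{a'}\gamma+\gamma.
\]
In the last term of each formula, $a$ is renamed $a'$.
\end{lemma}

\begin{proof}
The fibre product of $j_a$ and $j_{a'}$ has two open and closed parts, according to whether the two $e$-tails are distinct or equal. On the second part, $j_{a'}^!$ is multiplication by $c_1(\Theta)$. Hence
\[
\partial_{a'}T_af=T_a\partial_{a'}f-(z+\psi_{a'})f.
\]
For any Laurent series $G$, the value of $[(z+\psi)G]_+$ at $z=-\psi$ is the coefficient of $z^{-1}$ in $G$. Taking $G=zf/\Pi$ gives the first formula.

The fibre product of $\cB_K$ and $j_{a'}$ also has two parts, according to whether $y$ lies on the chosen $e$-tail. The part where it does not contributes $B_a\partial_{a'}\gamma$. The other part is $\cS_{K\sqcup a'}\times_{\bbP^N}\cZ$. There $j^!_{a'}$ is the Gysin map of the origin of $\cA$, so the contribution is $(\Pi/z)\gamma$ by Lemma \ref{lem:tail}. The second formula follows.
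\end{proof}

\subsection{The universal formula}

We write $R^k$ for the creation of $k$ new markings, and $b^k$ for the morphism which turns these markings into basepoints.

\begin{theorem}\label{thm:universal}
For every $\gamma\in A_*(\cS_K)$ we have, in $A_*(P_K^-)$,
\[
\gamma|_{P^-}=\sum_{k\geq0}\frac1{k!}\,(b^k\circ c)_*\big((R^k\gamma)|_{P^+}\big).
\]
\end{theorem}

\begin{proof}
Call the right hand side $\Psi(\gamma)$. The stack $\cS_K$ is empty for large $|K|$, so we can use descending induction on $|K|$.

Pushforward along a finite surjection is surjective with rational coefficients, as one sees by stratifying the target so that the map is flat. So, by excision, the kernel of the restriction to $P^-$ is the image of $T_a$. Likewise, $A_*(P^-)$ is spanned by the image of $b_{a*}$ and by the classes of integral substacks meeting $P^+$. It therefore suffices to treat three kinds of classes.

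Let $\gamma=T_af$. Put $U_k=(b^{k+1}\circ c)_*((R^k\res f)|_{P^+})$. The preimage of $P^+$ under $j_a$ is $P^+\times_{\bbP^N}\cT^+$. By \eqref{eq:cj} and Lemma \ref{lem:tail}, the class $T_aR^kf$ contributes $U_k$ after restriction and pushforward. The operator $\res$ commutes with $R$, and $b^k$ is symmetric in the markings. So Lemma \ref{lem:commute} gives
\[
\Psi(T_af)=\sum_k\frac{U_k-kU_{k-1}}{k!}=0=(T_af)|_{P^-}.
\]

Let $\gamma=B_a\gamma'$. The image of $B_a$ restricts to zero on $P^+$. So Lemma \ref{lem:commute} and induction give
\[
\Psi(B_a\gamma')=\sum_k\frac{k}{k!}(b^k\circ c)_*\big((R^{k-1}\gamma')|_{P^+}\big)=b_{a*}\Psi(\gamma')=b_{a*}(\gamma'|_{P^-})=(B_a\gamma')|_{P^-}.
\]

Finally, let $\gamma=[V]$, where $V$ is integral and meets $P^+\cap P^-$. Put $V^-=V\cap P^-$, so that $V\subseteq c^{-1}(V^-)$. The morphism $c$ is an isomorphism over $P^+\cap P^-$, so the term $k=0$ equals $[V^-]$. By \eqref{eq:cj}, each term with $k\geq1$ is supported on the intersection of $V^-$ with the image of $b$. This is a Deligne--Mumford stack of dimension less than $\dim V$, while the term has dimension $\dim V$. So the term vanishes.
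\end{proof}

\section{Logarithmic quasimaps}\label{sec:log}

From now on we are in setting (G) or (N). Logarithmic structures are fine and saturated, and so are fibre products of logarithmic stacks.

\subsection{Logarithmic maps to $\cA^r$}

A logarithmic map from a logarithmic curve $C$ to $\cA^r$ is a section $\alpha\in\Gamma(C,\overline M_C)^r$. Equivalently, it is a non-negative piecewise linear function on the tropicalisation of $C$. It defines line bundle-section pairs $(\cO(\alpha_i),\sigma_i)$.

Let $\fV=\fV_{g,n|M}$ be the stack of such maps with slope zero on all legs. Light markings carry no logarithmic structure. The stack $\fV$ is logarithmically \'etale over $\fM_{g,n|M}$ by \cite{AW18}. So it is normal and of pure dimension, and the locus of trivial logarithmic structure is dense.

\begin{lemma}\label{lem:finite}
The forgetful morphism $\fV\to\fM_{g,n|M}(\cA^r)$ is finite.
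\end{lemma}

\begin{proof}
For a projective simple normal crossings pair, the stack of stable logarithmic maps is finite over the stack of ordinary stable maps \cite{Che14,AC14}. We reduce to this case.

Given $(C,L_i,s_i)$, write $L_i=L_i'\otimes(L_i'')^{-1}$ with $L_i'$ and $L_i''$ very ample and without $H^1$. The complete linear systems and the sections $s_i$ embed $C$ in the total space $Z$ of $\bigoplus_i\cO(1,-1)_i$, over a product of $2r$ projective spaces. The bundle $T_{Z/\cA^r}$ is a quotient of a sum of bundles $\cO(1,0)_i$ and $\cO(0,1)_i$, so it has no $H^1$ on $C$. Hence the morphism from stable maps to $Z$ to $\fM_{g,n}(\cA^r)$ is smooth at this point. Now compactify $Z$ to a product of $\bbP^1$-bundles, and descend finiteness.
\end{proof}

The value of $\alpha$ at a heavy or light marking $x_a$ is a morphism $p^a\colon\fV\to\cA^r$, which we call the \emph{position} of $x_a$. Let $\xi^a_i$ be the corresponding sections.

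Choose contact orders $v^a\in\bbZ^r$ at all the markings. Following \cite{BNR24b}, the \emph{puncturing locus} in $\fV$ is cut out by the $\xi_i^a$ with $v_i^a<0$. On this locus, $\sigma_i$ vanishes identically near each such marking. So the formulas
\begin{equation}\label{eq:twist}
L_i=\cO(\alpha_i)\Big(\sum_av_i^ax_a\Big),\qquad s_i=\sigma_i\prod_ax_a^{v_i^a}
\end{equation}
define a morphism from the puncturing locus to $\fM_{g,n|M}(\cA^r)$. Twisting by an effective combination of the markings is a closed embedding of this stack into itself. Hence the morphism \eqref{eq:twist} is finite, by Lemma \ref{lem:finite}.

\subsection{Insertions}

Let $\PP$ be the ring of continuous functions on $\bbR^r_{\geq0}$ which are polynomial, with rational coefficients, on the cones of some rational fan. Let $\PP_v$ be the ideal of functions vanishing on $\{p_i=0\}$ for every $i$ with $v_i<0$.

A smooth fan $\Sigma$ with support $\bbR_{\geq0}^r$ defines a proper birational morphism $\cA_\Sigma\to\cA^r$. The piecewise polynomials on $\Sigma$ form its Stanley--Reisner ring, and a monomial acts by intersection with boundary divisors of $\cA_\Sigma$. An element of $\PP_v$ is a combination of monomials which lie in $\PP_v$. So it defines a bivariant class supported over $\cA_v^-$. This construction is linear over piecewise polynomials. It is compatible with refining $\Sigma$ and with taking roots of the boundary divisors.

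\begin{definition}
The space of \emph{insertions} is
\[
\cH=\bigoplus_{v\in\bbZ^r}A^*(D_v)\otimes\PP_v[\psi]\,\vartheta^v.
\]
The sum $\cR=\bigoplus_v\PP_v\,\vartheta^v$ is a subring of the group ring $\PP[\bbZ^r]$. The space of \emph{ambient insertions} is $\cH^\amb=A^*(X)\otimes\cR[\psi]$. It maps to $\cH$ by restriction.
\end{definition}

\begin{construction}\label{constr:class}
Choose an insertion $\phi_a=\gamma_a\varphi_a\psi^{k_a}\vartheta^{v^a}$ at each marking, and assume that it is ambient if $a\in M$. Choose smooth fans $\Sigma_a$ on which the $\varphi_a$ are defined. Let
\[
\tV=\fV\times_{\prod_a\cA^r}\prod_a\cA_{\Sigma_a},
\]
and let $\fP\subseteq\tV$ be the preimage of the puncturing locus. Then $\prod_a\varphi_a\cap[\tV]$ lies in $A_*(\fP)$. On the stack
\[
\cQ^{\log}=\cQ_{g,n|M,\beta}\times_{\fM_{g,n|M}(\cA^r)}\fP,
\]
the evaluation at a heavy marking $a$ lands in $D_{v^a}$, by \eqref{eq:twist}. We define
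\[
\langle\phi_1,\dots,\phi_n\mid\phi_M\rangle_{g,\beta}=\iota_*\Big(\prod_a\ev_a^*(\gamma_a)\psi_a^{k_a}\cap\sfs^!\Big(\prod_a\varphi_a\cap[\tV]\Big)\Big)\in A_*(\cP_{g,n,\deg(\beta,M)}).
\]
This class is independent of the fans, by the projection formula. A superscript $e$ denotes its restriction to $P^e$. The degree of the restriction to $P^0$ is written $\langle\ \rangle^{\GW}$.
\end{construction}

\begin{remark}
The preimage of $P^0$ is empty unless $M=\emptyset$. In that case it is the space of stable logarithmic maps, with punctures, modified by the fans $\Sigma_a$. For $v^a\geq0$ and $\varphi_a=1$ we recover the virtual class of \cite{Che14,AC14,GS13}; see \cite{AW18}. For $\varphi_a=\prod_{v_i^a<0}p_i$ we recover the refined punctured class of \cite{BNR24b}. In setting (G), with $v^a\geq0$, $\varphi_a=1$ and $e\gg0$, we recover the logarithmic quasimaps of \cite{Sha24}.
\end{remark}

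\subsection{The operator $E$}

For $v\in\bbZ^r$, let $\lambda_v(p)=\min_{v_i<0}p_i/|v_i|$. This is the time at which the ray $p+\ell v$ leaves the orthant. It is $\infty$ if $v\geq0$.

\begin{construction}\label{constr:E}
Let $\Phi\in\PP$ and $p\in\bbR_{\geq0}^r$. Choose $0=\ell_0\leq\dots\leq\ell_m=\lambda_v(p)$ such that $\ell\mapsto\Phi(p+\ell v)$ agrees on $[\ell_{k-1},\ell_k]$ with a polynomial $\Phi_k(\ell)$. Put
\begin{equation}\label{eq:E}
(E_v\Phi)(p)=\sum_{k=1}^m\Phi_k(\theta)\Big(\frac{\theta}{\theta-\ell_{k-1}}-\frac{\theta}{\theta-\ell_k}\Big),
\end{equation}
where $\theta/(\theta-\infty)=0$. The sum does not change when an interval is subdivided. We substitute $\theta=-z-\psi$, expand in $z^{-1}$, and set $E(\Phi\vartheta^v)=(E_v\Phi)\vartheta^v$. We extend $E$ linearly over Chow classes and $z$.
\end{construction}

The $\ell_k$ can be chosen uniformly in $p$. Given finitely many fans, consider the hyperplanes spanned by their walls. For those which do not contain $v$, truncate to $[0,\lambda_v(p)]$ the times at which the line $p+\ell v$ crosses them, and sort these times. We obtain piecewise linear functions $\ell_k$. On a sufficiently fine smooth fan $\Sigma$ they have the following property.
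\begin{itemize}
\item[($*$)] Each finite $\ell_k$ is linear on each $\sigma\in\Sigma$, and $\{p+\ell v\colon p\in\sigma,\ \ell_{k-1}(p)\leq\ell\leq\ell_k(p)\}$ lies in a cone of each of the given fans.
\end{itemize}

\begin{lemma}\label{lem:E}
\begin{enumerate}[(i)]
\item We have $E_v\Phi\in\PP_v[\psi]((z^{-1}))$.
\item If $v\geq0$, then $E_v1=1$. Otherwise $E_v1=\lambda_v/(z+\psi+\lambda_v)$.
\item If $\Phi\in\PP_v$, then $E_v\Phi$ is a polynomial in $\theta$ with constant term $\Phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
By ($*$), the coefficients of \eqref{eq:E} are polynomial on each closed cone of $\Sigma$. They vanish where $\lambda_v=0$. This proves (i), and (ii) is the case $m=1$. For (iii), fix $p$ with $\lambda_v(p)>0$ and discard the intervals of length zero. With $\Phi_{m+1}=0$, the sum becomes
\[
\Phi_1(\theta)+\sum_{k\geq1}\big(\Phi_{k+1}(\theta)-\Phi_k(\theta)\big)\frac{\theta}{\theta-\ell_k}.
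\]
Each difference vanishes at $\theta=\ell_k$. For $k<m$ this is continuity, and for $k=m$ it is the condition $\Phi\in\PP_v$. So the sum is a polynomial, whose value at $\theta=0$ is $\Phi(p)$.
\end{proof}

\begin{definition}\label{def:mu}
Let $\deg(\beta,M)>0$ and let $\phi_M$ be light insertions. Put $v=\sum_{a\in M}v^a-D\cdot\beta$ and $\Phi=\prod_{a\in M}\varphi_a$, and let $\omega$ be as in Section \ref{subsec:I}. We define
\[
\hat I_\beta(\phi_M)=\Gamma_\beta(z)\,I_\beta(\omega)\,\Phi\,\vartheta^v,\qquad\mu_\beta(\phi_M)=\big[zE\hat I_\beta(\phi_M)\big]_+\Big|_{z=-\psi}\in\cH.
\]
\end{definition}

If $D_i\cdot\beta<0$, then $M=\emptyset$ and $v_i>0$. So $I_\beta(\omega)$ does restrict to $D_v$. For $M=\emptyset$, Lemma \ref{lem:E}(ii) gives \eqref{eq:introI}.

\section{The wall-crossing formula}\label{sec:splitting}

\subsection{Splitting off a tail in $\cA^r$}

In this subsection we fix the data of Construction \ref{constr:class}, a decomposition $M=M'\sqcup M''$ and a vector $d\in\bbZ^r$. We assume that $d\geq0$ or $M''=\emptyset$. Put
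\[
v=\sum_{a\in M''}v^a-d,\qquad\Phi=\prod_{a\in M''}\varphi_a,\qquad\varphi'=\prod_{a\notin M''}\varphi_a,\qquad\fD=\fM_{g,n+1|M'}\times\fT_{M''}.
\]
The base change of $\tV$ along $j$ decomposes according to the slope of $\alpha$ along the edge leading to the tail. Let $\tV_d$ be the part where this slope is $v$, and let $\fP_d\subseteq\tV_d$ be its puncturing locus. This is the part on which the bundles \eqref{eq:twist} have degree $d$ on the tail.

Choose $\Sigma$ and $\ell_0,\dots,\ell_m$ satisfying ($*$) for the fans $\Sigma_a$ with $a\in M''$. Take roots of the boundary divisors of $\cA_\Sigma$, so that the finite $\ell_k$ become integral. Let $\fP'\subseteq\tV'$ be the stacks of Construction \ref{constr:class} for the curve without the tail. At the new marking $\star$ we use the contact order $v$ and this modification of $\cA^r$. We write $p$ for the position of $\star$.

Since $d_i<0$ implies $v_i>0$, evaluation at $\star$ maps $\fP'$ to $\cA_d^-$. Put
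\[
\fB=\fP'\times_{\cA_d^-}\fT_{M'',d}.
\]
By \eqref{eq:affine}, this is an affine bundle over $\fP'\times\fT_{M''}$, so $A_*(\fB)=A_*(\fP')[z]$. Gluing defines a proper morphism from $\fB$ to $\fD(\cA^r)$, the base change of $\fM_{g,n|M}(\cA^r)$ to $\fD$.

\begin{proposition}\label{prop:split}
There are a stack $Y$, proper morphisms $Y\to\fP_d$ and $Y\to\fB$ over $\fD(\cA^r)$, and a class $\eta\in A_*(Y)$ whose pushforwards are respectively
\[
j^!\Big(\prod_a\varphi_a\cap[\tV]\Big)\Big|_{\fP_d}\qquad\text{and}\qquad\Gamma_d(z)\,(E_v\Phi)\,\varphi'\cap[\tV'].
\]
In particular, the second expression is a polynomial in $z$.
\end{proposition}

\begin{proof}
\emph{Step 1: the boundary divisor.} Let $t$ be the tautological section on $\Tot(\Theta)\to\fD$. Give $\Tot(\Theta)$ the logarithmic structure defined by the boundary of $\fD$ and by $t$, and let $\ell$ be the generator corresponding to $t$. On the zero section, this is the structure pulled back along $j$, and $\ell$ is the length of the new edge.

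Let $\fW_0$ be the logarithmic stack over $\Tot(\Theta)$ which parametrises points of $\fV_{g,n+1|M'}$ satisfying two conditions. First, $p+\ell v\geq0$. Second, the position of each original marking $a$ lifts to $\cA_{\Sigma_a}$, where the position of $a\in M''$ is defined to be $p+\ell v$.

A piecewise linear function on the glued curve, with slope $v$ on the new edge, is determined by its restriction to the main part. Its value on the tail is $p+\ell v$. So the fibre of $\fW_0$ over $t=0$ is $\tV_d$. Both $\tV$ and $\fW_0$ are logarithmically smooth, so in each of them the smoothing parameter is a non-zero-divisor. Hence, on $\tV_d$,
\begin{equation}\label{eq:div}
j^![\tV]=[\tV_d]=\ell\cap[\fW_0].
\end{equation}

\emph{Step 2: a semistable model.} Let $\fU=\tV'\times\fT_{M''}$. Let $\fW$ be the logarithmic stack over $\Tot_\fU(\Theta)$ on which $\ell\leq\ell_m$ and $\ell$ is locally comparable with each $\ell_k$. By ($*$), it is obtained from $\fW_0$ by a subdivision and a root construction. So $\fW\to\fW_0$ is proper and birational.

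Let $\varepsilon_k$ be the section of $\cO(\ell_k-\ell_{k-1})$ on $\fU$. The stack $\fW$ is covered by the charts $\{\ell_{k-1}\leq\ell\leq\ell_k\}$. The $k$-th chart is
\[
\{t_k't_k''=\varepsilon_k\}\subset\Tot_\fU\big(\Theta(-\ell_{k-1})\oplus\Theta^{-1}(\ell_k)\big).
\]
Let $N_k=\{t_k'=t_k''=0\}$. It is the intersection of the Cartier divisors on $\fW$ attached to $(\ell-\ell_{k-1})^+$ and $(\ell_k-\ell)^+$, and it maps isomorphically onto $\{\varepsilon_k=0\}\subset\fU$. If $\ell_m=\infty$, the last chart is $\Tot_\fU(\Theta(-\ell_{m-1}))$ and $N_m\cong\fU$ is its zero section. In that case, every factor involving $\ell_m$ is to be omitted below. In all cases $t$ vanishes on $N_k$.

Let $Y\subseteq\fW$ be cut out by $t$ and by the puncturing conditions of the original markings. Put
\[
\eta=\ell\cdot\Phi(p+\ell v)\cdot\varphi'\cap[\fW]\in A_*(Y).
\]
By \eqref{eq:div} and the projection formula, its pushforward to $\fP_d$ is as claimed.

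If $v_i<0$, then $p_i\geq|v_i|\ell$, so $\xi_i^\star$ vanishes on $Y$. Thus $Y$ maps to $\fP'$. The pairs \eqref{eq:twist} on the glued curve restrict on the main part to the pairs \eqref{eq:twist} with contact order $v$ at $\star$. Their restriction to the tail is a point of $\fT_{M'',d}$. This defines $Y\to\fB$. It is proper, because both stacks are proper over $\fD(\cA^r)$.

\emph{Step 3: moving the class to the $N_k$.} Put
\[
F=\prod_{k=0}^m(\ell-\ell_k),\qquad F_k=\frac{F}{(\ell-\ell_{k-1})(\ell_k-\ell)}.
\]
These are polynomials in $\ell$ and the $\ell_k$. On the cone $0\leq\ell\leq\ell_m$ we have
\[
F=\sum_{k=1}^mF_k\cdot(\ell-\ell_{k-1})^+(\ell_k-\ell)^+,
\]
since only the $k$-th term can be non-zero on the $k$-th region. Pull this identity back to a smooth subdivision of the cone, cap with the fundamental class and push forward. We get $F\cap[\fW]=\sum_kF_k\cap[N_k]$. Applying the bivariant class which defines $\eta$ gives
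\begin{equation}\label{eq:nodes}
F\cap\eta=\sum_kF_k\cdot\big(\ell\,\Phi(p+\ell v)\,\varphi'\cap[N_k]\big)\quad\text{in }A_*(Y).
\end{equation}

\emph{Step 4: pushing forward.} The $k$-th term of \eqref{eq:nodes} lives on $N_k\cap Y$, which is a closed substack of $\fP'\times\fT_{M''}$. Its map to $\fB$ is a section of the affine bundle over this substack. So the pushforward of the term to $\fB$ is $\Gamma_d(z)$ times the pullback of its class in $A_*(\fP'\times\fT_{M''})$.

To compute this class, write $\Phi$ as a polynomial in piecewise linear functions $\kappa$ on the fans $\Sigma_a$. Along $N_k$ the $k$-th interval has non-zero length. So there $\kappa(p+\ell v)=\kappa_k(p)+n_k\ell$, with $\kappa_k$ piecewise linear and $n_k$ locally constant. The associated line bundle on $N_k$ is $\cO(\kappa_k)\otimes\Theta^{n_k}$. Therefore $\ell$ acts as $\theta$, and $\Phi(p+\ell v)$ acts as the function $\Phi_k(\theta)$ of Construction \ref{constr:E}. Moreover $[N_k]=(\ell_k-\ell_{k-1})\cap[\fU]$.

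With $\ell=\theta=-z-\psi$, the class $F$ is a polynomial in $z$ with leading coefficient $\pm1$. So we may divide by it in $A_*(\fP')((z^{-1}))$. The pushforward of $\eta$ to $\fB$ is then
\[
\Gamma_d(z)\sum_k\frac{\theta\,\Phi_k(\theta)\,(\ell_k-\ell_{k-1})}{(\theta-\ell_{k-1})(\ell_k-\theta)}\,\varphi'\cap[\tV'].
\]
The sum is \eqref{eq:E}.
\end{proof}

\subsection{Splitting off a tail in $X$}

Write $\phi$ for the list of heavy insertions. Fix $e\geq1$ with $e(2g-2+n)+\deg(\beta,M)>0$. We restrict all classes to the semistable loci of Section \ref{sec:universal}.

\begin{theorem}\label{thm:splitting}
We have
\[
\partial_\star\langle\phi\mid\phi_M\rangle_{g,\beta}=\Pi_e(z)\sum\big\langle\phi,\,E\hat I_{\beta''}(\phi_{M''})\mid\phi_{M'}\big\rangle_{g,\beta'},
\]
where the sum is over $\beta=\beta'+\beta''$ and $M=M'\sqcup M''$ with $\deg(\beta'',M'')=e$. Consequently,
\[
R_\star\langle\phi\mid\phi_M\rangle_{g,\beta}=\sum\langle\phi,\mu_{\beta''}(\phi_{M''})\mid\phi_{M'}\rangle_{g,\beta'}.
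\]
\end{theorem}

\begin{proof}
The Gysin map $j^!$ commutes with $\iota_*$, with $\sfs^!$ and with the evaluation and cotangent classes. By Lemma \ref{lem:Q}(iii), we may treat each splitting of $(\beta,M)$ separately. Put $d=D\cdot\beta''$. Since $\sfs^!$ commutes with proper pushforward, Proposition \ref{prop:split} allows us to replace $\fP_d$ by $\fB$, equipped with the class
\[
G(z)=\Gamma_d(z)\,(E_v\Phi)\,\varphi'\cap[\tV']\in A_*(\fP')[z].
\]

Let $\cQ'=\cQ_{g,n+1|M',\beta'}\times_{\fM_{g,n+1|M'}(\cA^r)}\fP'$. We have $X\times_{\cA^r}\cA^-_d=D^-_d$. So, by Lemma \ref{lem:Q}(iii), the derived base change of $\sfs$ to $\fB$ is
\[
\cQ'\times_{D_d^-}\cT_{\beta'',M''}\to\fP'\times_{\cA_d^-}\fT_{M'',d}=\fB.
\]
Its composite with the smooth morphism $\fB\to\fP'$ also factors as
\[
\cQ'\times_{D_d^-}\cT_{\beta'',M''}\xrightarrow{\ f\ }\cQ'\times_{\bbP^N}\cT_e\longrightarrow\cQ'\longrightarrow\fP'.
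\]
By functoriality of Gysin maps, the class we want is $f^!$ of the class $\sfs^!G(z)\in A_*(\cQ')[z]$, capped with the insertions.

The morphism $f$ is a base change of the proper quasi-smooth morphism from $\cT_{\beta'',M''}$ to the smooth stack $D_d^-\times_{\bbP^N}\cT_e$. Let $\omega$ be the product of the evaluation and cotangent classes at the markings in $M''$. By \eqref{eq:defI}, the operator $f_*(\omega\cap f^!(-))$ is multiplication by $\Pi_e(z)\,\ev_\star^*I_{\beta''}(\omega)$. The remaining insertions are pulled back from $\cQ'$. Pushing forward along $\iota$ gives the first formula. The second follows from the definitions of $R$ and $\mu$.
\end{proof}

\subsection{Crossing all the walls}

Given integers $e_1,\dots,e_k$ between $1$ and $e$, we define a morphism
\[
c_{\vec e}\colon P^0_{g,n+k,h-\sum e_a}\to P^e_{g,n,h}.
\]
For $e'=1,\dots,e$ in turn, we contract the $e'$-tails and then replace each marking $n+a$ with $e_a=e'$ by a basepoint of length $e'$.

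\begin{theorem}\label{thm:wallcrossing}
In setting (G) or (N), let $e\geq1$ and $e(2g-2+n)+\deg(\beta,M)>0$. Then
\[
\langle\phi\mid\phi_M\rangle^e_{g,\beta}=\sum_{k\geq0}\frac1{k!}\sum c_{\vec e\,*}\big\langle\phi,\mu_{\beta_1}(\phi_{M_1}),\dots,\mu_{\beta_k}(\phi_{M_k})\big\rangle^0_{g,\beta_0}.
\]
The inner sum is over $\beta=\beta_0+\dots+\beta_k$ and $M=M_1\sqcup\dots\sqcup M_k$ such that $e_a=\deg(\beta_a,M_a)$ satisfies $1\leq e_a\leq e$ for $a=1,\dots,k$.
\end{theorem}

\begin{proof}
Apply Theorem \ref{thm:universal} to $\langle\phi\mid\phi_M\rangle_{g,\beta}$. The new insertions lie in $\cH$, so Theorem \ref{thm:splitting} can be iterated to compute $R^k$. This gives
\[
\langle\phi\mid\phi_M\rangle^e_{g,\beta}=\sum_k\frac1{k!}\sum(b^k\circ c)_*\big\langle\phi,\mu_{\beta_1}(\phi_{M_1}),\dots,\mu_{\beta_k}(\phi_{M_k})\mid\phi_{M_0}\big\rangle^{e-1}_{g,\beta_0},
\]
where now every $e_a$ equals $e$. Each term on the right, with $n'$ heavy markings and degree $h'$, satisfies $e(2g-2+n')+h'>0$. For $e\geq2$ this implies $(e-1)(2g-2+n')+h'>0$, so we can continue down to $P^0$. There, the terms which still have light markings vanish. Finally, summing over the $e_a$ in all orders turns the product of the factors $1/k!$ for the different walls into a single factor $1/k!$.
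\end{proof}

\begin{remark}
The proof of Theorem \ref{thm:universal} is unchanged if all stacks are multiplied by a projective variety $Z$. Taking $Z=\prod_{a\leq n}D_{v^a}$ and recording the evaluation maps lifts Theorem \ref{thm:wallcrossing} to $A_*(P^e\times Z)$. So arbitrary cohomology classes may be inserted at the first $n$ markings.
\end{remark}

In setting (G), let $\delta(\beta)=\beta(\det\mathbb T_\fX)-\sum_iD_i\cdot\beta$. This is the degree of $-(K_X+D)$ on a quasimap of class $\beta$.

\begin{corollary}\label{cor:Fano}
In setting (G), assume one of the following.
\begin{enumerate}[(i)]
\item We have $\delta(\beta)\geq2$ for every non-zero class $\beta$ of a quasimap.
\item The variety $X$ is toric, with its Cox presentation, each $D_i$ is nef or is a torus invariant prime divisor, and $-(K_X+D)$ is ample.
\end{enumerate}
Then $\langle\phi\rangle^e_{g,\beta}=c_*\langle\phi\rangle^0_{g,\beta}$ for all $g,\beta,\phi$ and $e$ as in Theorem \ref{thm:wallcrossing}.
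\end{corollary}

\begin{proof}
A count of virtual dimensions in \eqref{eq:defI} shows that $\Gamma_\beta I_\beta$ is homogeneous of degree $-\delta(\beta)$. By Lemma \ref{lem:E}(ii), $\mu_\beta$ vanishes if $\delta(\beta)\geq2$. It also vanishes if $\delta(\beta)=1$ and some $d_i$ is positive. This proves case (i).

In case (ii), quasimap classes are effective curve classes \cite[Lemma 3.1.3]{CK10}. So it remains to treat $\delta(\beta)=1$ and $d\leq0$. Then $\mu_\beta$ is given by the component of $zI_\beta$ in $A^0(D_d^-)$. The class $I_\beta$ is supported on the intersection $F$ of the toric divisors $D_\rho$ with $D_\rho\cdot\beta<0$. Every $D_i$ with $d_i<0$ is one of these divisors.

Suppose that $\mu_\beta\neq0$. Then $F$ is non-empty and has the same codimension as $D^-_d$, so all these $D_\rho$ are components of $D$. Hence $1=\delta(\beta)=\sum_\rho(D_\rho\cdot\beta)^+$. Let $u_\rho$ be the ray generators. The relation $\sum_\rho(D_\rho\cdot\beta)u_\rho=0$ now places one ray inside the cone of $F$, of which it is not a face. This is impossible in a fan.
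\end{proof}

\section{The mirror theorem}\label{sec:mirror}

\subsection{Statement}

For $\Phi\in\PP$, let $\overline\Phi\in\bbQ[p_1,\dots,p_r]$ be its pushforward along $\cA_\Sigma\to\cA^r$. By \cite{Bri96}, on any simplicial fan on which $\Phi$ is defined,
\begin{equation}\label{eq:Brion}
\overline\Phi=\sum_\sigma\Phi|_\sigma\,\frac{p_1\cdots p_r}{l_{\sigma,1}\cdots l_{\sigma,r}}.
\end{equation}
Here $\sigma=\{l_{\sigma,1},\dots,l_{\sigma,r}\geq0\}$ runs over the maximal cones, and the linear forms are scaled to have determinant $\pm1$. For an insertion $\phi=\gamma\varphi\vartheta^v$ we define
\begin{equation}\label{eq:pairing}
(\phi,\gamma'\Phi\,\vartheta^{-v})=\int_{D_v}\gamma\gamma'\,\frac{\overline{\varphi\Phi}(D_1+v_1z,\dots,D_r+v_rz)}{\prod_{v_i\neq0}(D_i+v_iz)}.
\end{equation}
The pairing is zero on all other powers of $\vartheta$.

In setting (N), let $\bt$ be a power series with coefficients in $\cH^\amb$ and with no constant term, in the Novikov variables and finitely many other variables. In setting (G), let $\bt=0$. Put
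\[
\hat I(\bt,z)=1+\sum_{(\beta,k)\neq(0,0)}\frac{q^\beta}{k!}\hat I_\beta(\underbrace{\bt,\dots,\bt}_k),\qquad\mu(\bt)=\big[zE\hat I(\bt,z)-z\big]_+\Big|_{z=-\psi}.
\]
In setting (N), equation \eqref{eq:J} shows that $\hat I=\sum_\beta q^\beta\Gamma_\beta J_\beta(\bt,z)\vartheta^{-D\cdot\beta}$, where the $J$-function of $X$ is extended linearly over $\cR$.

\begin{theorem}\label{thm:mirror}
In setting (G) or (N), for every insertion $\phi=\gamma\varphi\vartheta^v$,
\[
\sum_{\beta,k}\frac{q^\beta}{k!}\Big\langle\frac{\phi}{z(z-\psi)},\mu(\bt),\dots,\mu(\bt)\Big\rangle^{\GW}_{0,1+k,\beta}=\big[(\phi,\hat I(\bt,z))\big]_{\leq-2}.
\]
Unstable terms are zero. In setting (N), the map $\bt\mapsto\mu(\bt)$ is a bijection on the set of series with coefficients in $\cH^\amb$ and no constant term.
\end{theorem}

To extract an invariant $\langle\phi\psi^l,\phi_1,\dots,\phi_k\rangle^{\GW}_{0,\beta}$ with ambient $\phi_a$, one solves $\mu(\bt)=\sum_ax_a\phi_a$ order by order and takes the coefficient of $q^\beta x_1\cdots x_kz^{-l-2}$.

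\subsection{Proof of the mirror theorem}

We first compute the invariants in the last non-empty chamber.

\begin{lemma}\label{lem:last}
Let $e=\deg(\beta,M)>0$ and $l\geq0$. The degree of $\langle\phi\psi^l\mid\phi_M\rangle^{e-1}_{0,\beta}$ is the coefficient of $z^{-l-2}$ in $(\phi,\hat I_\beta(\phi_M))$.
\end{lemma}

\begin{proof}
Put $d=D\cdot\beta$ and $\Phi=\prod_{a\in M}\varphi_a$. Both sides vanish unless $d=v+\sum_{a\in M}v^a$, so assume this.

The stack $P^{e-1}_{0,1,e}$ is $\cT_e^+$, so the source curve is smooth and $\psi=z$. Over smooth curves, $\fV=\cA^r\times\fT_M$ and all the markings have the same position $p$. Restricting \eqref{eq:twist} to $\infty$ gives $p_i=D_i+v_iz$.

Let $U$ be the set of indices $i$ for which some marking has negative $i$-th contact order. The puncturing locus is $\{\xi_i=0\colon i\in U\}$. Pushforward from it to $\fV$ is multiplication by $\prod_{i\in U}p_i$, which is injective. So $\varphi\Phi\cap[\tV]$ pushes forward to the class $\overline{\varphi\Phi}(p)/\prod_{i\in U}p_i$ on the puncturing locus.

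By \eqref{eq:twist}, this locus maps to the substack $\fT^v\subseteq\fT_{M,d}$ on which $s_i(\infty)=0$ whenever $v_i\neq0$. Both are vector bundles over the stack of line bundles on tails. For $\fT^v$, the $i$-th summand is $H^0(L_i)$ if $v_i=0$ and $H^0(L_i(-\infty))$ otherwise. For the puncturing locus, it is $0$ if $i\in U$ and $\cO(p_i)$ otherwise. The map is the inclusion of a subbundle. Hence, computing in the polynomial ring $\bbQ[D_1,\dots,D_r,z]$, the pushforward to $\fT^v$ is
\[
G(z)=\frac{\overline{\varphi\Phi}(p)}{\prod_{i\in U}p_i}\cdot\frac{\Gamma_d(z)\prod_{v_i=0}D_i}{\prod_{i\notin U}p_i}=\frac{\overline{\varphi\Phi}(p)\,\Gamma_d(z)}{\prod_{v_i\neq0}(D_i+v_iz)}.
\]

The base change of $\sfs$ to $\fT^v$ has source $\cT_{\beta,M}\times_{D_d^-}D_v$. By \eqref{eq:defI}, our class pushes forward to $\gamma z^lG(z)\Pi_e(z)I_\beta(\omega)$ on $D_v\times_{\bbP^N}\cT_e^+$. By Lemma \ref{lem:tail}, its degree is the coefficient of $z^{-1}$ in $\int_{D_v}\gamma z^{l+1}G(z)I_\beta(\omega)$.
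\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mirror}]
Let $e=\deg(\beta,M)>0$. If $e\geq2$, apply Theorem \ref{thm:wallcrossing} with $g=0$, $n=1$ and stability parameter $e-1$. Its hypothesis holds, since $-(e-1)+e>0$. The bound $e_a\leq e-1$ excludes only the term with $k=1$ and $\beta_0=0$, which is unstable. For $e=1$ the same expression holds trivially.

Take degrees and use Lemma \ref{lem:last}. Then put $\bt$ at every light marking, multiply by $q^\beta/|M|!$ and sum. This gives the identity, since the constant term $(\phi,1)$ does not depend on $z$.

In setting (N), every $\mu_\beta(\phi_M)$ is ambient. For a single light insertion $\phi_1=\gamma\varphi\psi^k\vartheta^v$, equation \eqref{eq:J} and Lemma \ref{lem:E}(iii) give
\[
\mu_0(\phi_1)=\big[\gamma(-z)^kE_v\varphi\big]_+\Big|_{z=-\psi}\vartheta^v=\phi_1.
\]
So every term of $\mu(\bt)-\bt$ is at least quadratic in $\bt$ or carries a factor $q^\beta$ with $\beta\neq0$. Bijectivity follows by successive approximation.
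\end{proof}

\subsection{Examples}

For $\bt$ with coefficients in $\cR$, the string equation gives $\hat I(\bt,z)=e^{\bt/z}\hat I(0,z)$. We write $J_\beta=J_\beta(0,z)$.

\begin{corollary}
In setting (N), let $-(K_X+D)$ be ample. For $\beta\neq0$ and contact orders $v,v^1,\dots,v^k\geq0$ with sum $D\cdot\beta$,
\[
\Big\langle\frac{\gamma\,\vartheta^v}{z(z-\psi)},\vartheta^{v^1},\dots,\vartheta^{v^k}\Big\rangle^{\GW}_{0,\beta}=\Big[\frac1{z^k}\int_{D_v}\frac{\gamma\,\Gamma_\beta\,J_\beta}{\prod_{v_i>0}(D_i+v_iz)}\Big]_{\leq-2}.
\]
\end{corollary}

\begin{proof}
Take $\bt=\sum_ax_a\vartheta^{v^a}$. For $\beta\neq0$, the class $\Gamma_\beta J_\beta$ is homogeneous of negative degree. So it can contribute to $\mu(\bt)$ only through the term of degree zero in $\bt$. If $D\cdot\beta\neq0$, this term acquires another factor $z^{-1}$ from Lemma \ref{lem:E}(ii). If $D\cdot\beta=0$, it is $J_\beta=O(z^{-2})$. Thus $\mu(\bt)=\bt$, and we apply Theorem \ref{thm:mirror}.
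\end{proof}

For log Calabi--Yau pairs, the piecewise linear terms do contribute.

\begin{example}\label{ex:PN}
Let $X=\bbP^N$ and $1\leq r\leq N$. Let $D_i$ have degree $w_i$, with $\sum_iw_i=N+1$, and let $Z=\bigcap_iD_i$. Put
\[
A(q,z)=\sum_{n\geq0}q^n\frac{\prod_i\prod_{l=1}^{nw_i}(w_iH+lz)}{\prod_{l=1}^n(H+lz)^{N+1}},\qquad a(q)=A|_{H=0}=\sum_na_nq^n.
\]
We compute the one-pointed invariants, which have contact order $nw$ in degree $n$.

Let $\lambda=\min_ip_i/w_i$ and take $\bt=\lambda\,t(q\vartheta^{-w})$, with $t\in q\bbQ[[q]]$. Along a ray of direction $-nw$, the function $\lambda$ is linear with slope $-n$. So \eqref{eq:E} gives
\[
E_{-nw}(\lambda^k)=\lambda(\lambda-n\theta)^{k-1}\qquad(n\geq1,\ k\geq0).
\]
Its leading term in $z$ is $\lambda(nz)^{k-1}$. Writing $[q^n]$ for a coefficient, we obtain
\[
\mu(\bt)=\sum_{n\geq1}q^n\,\frac{\lambda}{n}\,\vartheta^{-nw}\,[q^n]\big(e^{nt}a\big).
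\]

Now choose
\[
t=-\sum_{n\geq1}\frac{a_n}{n}q^n,\qquad Q=qe^{-t}.
\]
Then $d\log Q=a\,d\log q$. By the change of variables formula for residues, $[q^n](e^{nt}f)=[Q^n](f/a)$ for every series $f$. In particular $\mu(\bt)=0$.

With $u_i=p_i/w_i$, formula \eqref{eq:Brion} reads
\[
\overline{\lambda^k}=u_1\cdots u_r\sum_i\frac{u_i^{k-1}}{\prod_{i'\neq i}(u_{i'}-u_i)}.
\]
When every $u_i$ equals $u$, this is $(-1)^{r-1}\binom{k-1}{r-1}u^k=\sum_{l<r}(-1)^l\binom klu^k$. In \eqref{eq:pairing} we have $u=H+nz$. Theorem \ref{thm:mirror} therefore gives
\[
\Big\langle\frac{\gamma\,\vartheta^{nw}}{z(z-\psi)}\Big\rangle^{\GW}_{0,n}=\Bigg[\int_Z\frac{\gamma}{w_1\cdots w_r\,(H+nz)^r}\,[Q^n]\Bigg(\frac{A(q,z)}{a(q)}\,e^{tH/z}\sum_{l=0}^{r-1}\frac{(-t)^l(n+H/z)^l}{l!}\Bigg)\Bigg]_{\leq-2}.
\]

For a smooth plane cubic and $\gamma=1$, the first three values are $9$, $135/4$ and $244$. These are the known maximal tangency invariants \cite{Gat03}.

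For a line and a conic in $\bbP^2$, we have $a_n=\binom{2n}n$ and $t=-2\log(1+Q)$. The formula becomes
\[
\langle\vartheta^{(n,2n)}\rangle^{\GW}_{0,n}=-\frac1n[Q^n]\,t=\frac{2(-1)^{n-1}}{n^2}.
\]
This agrees with the multiple cover contribution \cite[Proposition 6.1]{GPS10} of the two lines tangent to the conic at the nodes of $D$. Omitting the piecewise linear mirror map would give $\binom{2n}n/n^2$ instead.
\end{example}

\end{document}
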